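\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title[LDC and the nilsystem criteria]{Locally decodable codes and the failure of the nilsystem criteria for multiple recurrence and convergence}
\author{Claude}
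\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that there is an increasing sequence of integers along which every irrational nilrotation is equidistributed, and in which the multiples of every integer have positive density, but which is not good for recurrence of three commuting transformations. A second sequence $(b_n)$ is good for convergence on all nilsystems, but not for the averages $\frac1N\sum_{n\le N}T^{b_n}f_1\cdot T^{2b_n}f_2$ of a single transformation. This gives negative answers to Frantzikinakis's Problem~4 for every $\ell\ge 3$ and to his Problem~3 for every $\ell\ge 2$. Both sequences consist of the directions in which a locally decodable code is read.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Our terminology for ergodic theory and nilmanifolds follows~\cite{HK18}. Transformations are invertible and preserve a probability measure $\mu$, and $Tf$ stands for $f\circ T$. We write $e(t)=e^{2\pi it}$, $\|t\|_\T$ for the distance from $t\in\R$ to $\Z$, and $\E_{x\in I}$ for the average over a finite set $I$. The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on the objects that are fixed during an argument, but not on its running indices.

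A sequence $a_1<a_2<\cdots$ of positive integers is {\em good for $\ell$-recurrence of commuting transformations} if, whenever $T_1,\ldots,T_\ell$ commute and $\mu(A)>0$, there is $n\in\N$ with
$$
\mu\left(A\cap T_1^{-a_n}A\cap\cdots\cap T_\ell^{-a_n}A\right)>0.
$$
It is {\em good for $\ell$-convergence of commuting transformations} if the averages
\begin{equation}\label{eq:averages}
\frac1N\sum_{n=1}^N T_1^{a_n}f_1\cdots T_\ell^{a_n}f_\ell
\end{equation}
converge in $L_2(\mu)$ for all such $T_1,\ldots,T_\ell$ and all $f_1,\ldots,f_\ell\in L_\infty(\mu)$. One speaks of recurrence or convergence {\em of powers} when the $T_i$ are required to be powers of one transformation.

An $s$-step {\em nilmanifold} is a quotient $X=G/\Gamma$ of an $s$-step nilpotent Lie group by a discrete cocompact subgroup. Equipped with Haar measure and translation by some $g\in G$, it is a {\em nilsystem}. When $X$ is connected and $(g^n\Gamma)$ is equidistributed in $X$, the element $g$ is called an {\em irrational nilrotation}. A {\em nilsequence} will mean a sequence $\psi(n)=F(g^nx)$ with $x\in X$ and $F\in C(X)$, and $\psi$ {\em has a mean along} $(a_n)$ if $\frac1N\sum_{n\le N}\psi(a_n)$ converges. Products of nilsequences are nilsequences. Hence, if all nilsequences have a mean along $(a_n)$, then for translations of a nilmanifold the averages~\eqref{eq:averages} converge everywhere for continuous $f_i$, and in $L_2$ for bounded $f_i$.

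For $\ell=1$ the spectral theorem reduces matters to rotations of the circle. A sequence is good for convergence if and only if every $n\mapsto e(n\theta)$ has a mean along it. It is good for recurrence provided that $(a_n\theta)$ is equidistributed modulo $1$ for every irrational $\theta$ and that $\{n:\ r\mid a_n\}$ has positive upper density for every $r\in\N$; this criterion goes back to Kamae and Mend\`es France~\cite{KM78}. For larger $\ell$ nilsystems are expected to replace rotations, because the {\em multiple correlations}
\begin{equation}\label{eq:correlation}
d\mapsto \int f_0\cdot T_1^df_1\cdots T_\ell^df_\ell\,d\mu
\end{equation}
are nilsequences up to errors that are small on average~\cite{BHK05,Fra15}. Two of the problems in Frantzikinakis's list~\cite{Fra16} make this expectation precise.
\begin{itemize}
\item Problem~3 asks, in particular, for a proof that a sequence which is good for $\ell$-convergence on $\ell$-step nilsystems is good for $\ell$-convergence of commuting transformations.
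\item Problem~4 asks for a proof that $(a_n)$ is good for $\ell$-recurrence of commuting transformations if $(g^{a_n}\Gamma)$ is equidistributed for every irrational nilrotation $g$ of a connected $\ell$-step nilmanifold, and $\{n:\ r\mid a_n\}$ has positive upper density for every $r\in\N$.
\end{itemize}

The second criterion was first conjectured, for powers, by Frantzikinakis, Lesigne and Wierdl~\cite{FLW09}, who verified that version for sequences whose range has positive density. For such sequences nilsequences also determine convergence, by a theorem of Frantzikinakis and Host~\cite{FH18}.

Other ways of reducing to nilsystems are known to fail. Bri\"et and Green~\cite{BG22} found a correlation~\eqref{eq:correlation} that is not a uniform limit of integral combinations of $2$-step nilsequences. Alweiss~\cite{Alw25} constructed a set that meets every nil-Bohr neighborhood of $0$ but is not a set of topological $2$-recurrence; see also~\cite{Gre26,AF26}. These examples do not decide the two problems. The sets used in~\cite{BG22,Alw25} already fail to be equidistributed under some irrational rotation of the circle, and neither paper establishes that nilsequences have means along its set.

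We show that both criteria are false, beginning with the one for recurrence.

\begin{theorem}\label{thm:recurrence}
Let $\delta:\N\to(0,1)$ tend to $0$. There is a set $\A=\{a_1<a_2<\cdots\}\subseteq\N$, with $|\A\cap[1,N]|\ge\delta(N)N$ for all large $N$, that has the following properties.
\begin{enumerate}
\item[(a)] For every irrational nilrotation $g$ of a connected nilmanifold $X$ of any step, and every $x\in X$, the sequence $(g^{a_n}x)$ is equidistributed in $X$. Moreover, every nilsequence has a mean along $(a_n)$.
\item[(b)] For every $r\in\N$ the set $\{n:\ r\mid a_n\}$ has positive density.
\item[(c)] There is a coloring of $\Z^2$ with $49$ colors in which no square
$$\{(x,y),(x+d,y),(x,y+d),(x+d,y+d)\},\qquad d\in\A,$$
is monochromatic.
\item[(d)] The sequence $(a_n)$ is good neither for $3$-recurrence nor for $3$-convergence of commuting transformations.
\end{enumerate}
\end{theorem}

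For convergence, two powers of a single transformation are enough.

\begin{theorem}\label{thm:convergence}
Let $\delta:\N\to(0,1)$ tend to $0$. There is a set $\B=\{b_1<b_2<\cdots\}\subseteq\N$, with $|\B\cap[1,N]|\ge\delta(N)N$ for all large $N$, such that every nilsequence, of any step, has a mean along $(b_n)$, while for some transformation $T$ and some $f_0,f_1,f_2\in L_\infty(\mu)$ the averages
$$
\frac1N\sum_{n=1}^N\int f_0\cdot T^{b_n}f_1\cdot T^{2b_n}f_2\,d\mu
$$
do not converge.
\end{theorem}

Thus the convergence criterion holds only for $\ell=1$, and the recurrence criterion fails for every $\ell\ge3$, even if nilmanifolds of all steps are admitted in the hypotheses. By~\cite{FH18}, a set as in Theorem~\ref{thm:convergence} cannot have positive density. Our results do not settle Problem~4 for $\ell=2$, nor the conjecture of~\cite{FLW09} for powers.

Our use of codes parallels the idea with which Bri\"et, Naor and Regev~\cite{BNR12} showed that threefold projective tensor products of $\ell_p$ spaces can fail to have finite cotype. A tensor power of a codeword of a locally decodable code is an elementary tensor of controlled norm, and the decoder supplies linear functionals whose values on this tensor can be prescribed independently by choosing the message. The integral in~\eqref{eq:correlation} is such a functional, indexed by $d$ and evaluated at $f_0\otimes\cdots\otimes f_\ell$. Codes were first used to build correlation sequences of transformations in~\cite{BG22}. Our task is to find codes whose decoding directions are well distributed on all nilmanifolds, and to prove that they are.

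\subsection{Locally decodable codes and multiple correlations}\label{sec:LDC}
In a locally decodable code~\cite{KT00}, each symbol of the message can be recovered from a bounded number of randomly located symbols of the codeword. The matching vector codes of Yekhanin~\cite{Yek08} and Efremenko~\cite{Efr12} encode a message $(\e_j)$ as a sum of characters $\sum_j\e_j\chi_j$. To recover $\e_J$, the decoder combines a few values of this sum along a direction $d$, using a sparse polynomial that vanishes at $\chi_j(d)$ for all $j\neq J$. We use an approximate version of this scheme over $\C$, with infinitely many message bits and the decoding polynomial $(z-1)(w-1)$. The decoder then reads the four corners of a square, as in the four-server protocol of~\cite{CGKS98}.

\begin{definition}[matching family]\label{def:matching}
Let $\alpha_j,\beta_j\in(0,1/2)$ satisfy $\sum_j(\alpha_j+\beta_j)<\infty$, and let $D_1,D_2,\ldots\subseteq\N$. These data form a matching family if for every $J\in\N$ and every $d\in D_J$,
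\begin{equation}\label{eq:matching}
\sum_{j=1}^\infty\Big|\big(e(\alpha_jd)-1\big)\big(e(\beta_jd)-1\big)-4\cdot\mathbf 1_{\{j=J\}}\Big|\le\frac1{20}.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:matching}
Suppose that we are given a matching family, and let $D=\bigcup_JD_J$.
\begin{enumerate}
\item[(i)] Some coloring of $\Z^2$ with $49$ colors has no monochromatic axis-parallel square with side length in $D$. Consequently, there are commuting $T,S$ and a set $A$ with $\mu(A)>0$ such that $\mu(A\cap T^{-d}A\cap S^{-d}A\cap(TS)^{-d}A)=0$ for all $d\in D$.
\item[(ii)] For every $\e\in\{0,1\}^\N$ there are commuting $T,S$ and $f\in L_\infty(\mu)$ such that for all $J\in\N$ and $d\in D_J$, the number
$$
\Re\int f\cdot T^d\overline f\cdot S^d\overline f\cdot(TS)^df\,d\mu
$$
is at least $0.98$ if $\e_J=0$, and at most $0.52$ if $\e_J=1$.
\end{enumerate}
\end{theorem}

The advantage of $(z-1)(w-1)$ is that it vanishes on two whole circles. To suppress the $j$th bit we need to control only one of $\alpha_jd$ and $\beta_jd$, so each of them can be left free for half of the directions $d$. This turns out to be enough for equidistribution.

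Specifically, put $m_j=1000j^2$, choose integers $k_j\ge2$, and let $Q_1=1$ and $Q_{j+1}=m_j^2k_jQ_j$. Every integer $d\ge0$ has a unique expansion
$$
d=\sum_{j\ge1}\left(s_j+t_jm_j+z_jm_j^2\right)Q_j,\qquad 0\le s_j,t_j<m_j,\quad 0\le z_j<k_j.
$$
Define
\begin{align*}
S_j&\eqdef\left\{s+tm_j+zm_j^2:\ 0\le s,t<m_j,\ st=0,\ 0\le z<k_j\right\},\\
S_j^*&\eqdef\left\{s+tm_j+zm_j^2:\ s=t=m_j/2,\ 0\le z<k_j\right\},
\end{align*}
and, with $\Sigma_0=\{0\}$,
\begin{equation}\label{eq:def A}
\Sigma_J\eqdef\sum_{j=1}^JQ_jS_j,\qquad D_J\eqdef\Sigma_{J-1}+Q_JS_J^*,\qquad \A\eqdef\bigcup_{J=1}^\infty D_J.
\end{equation}
Then $\Sigma_J\subseteq[0,Q_{J+1})$ and $D_J\subseteq[Q_J,Q_{J+1})$.

Take $\alpha_j=1/(m_jQ_j)$ and $\beta_j=1/(m_j^2Q_j)$. Modulo $1$, the numbers $\alpha_jd$ and $\beta_jd$ are within $1/m_j$ of $s_j/m_j$ and $t_j/m_j$, respectively. If $d\in D_J$ then $s_jt_j=0$ for $j\ne J$, while $s_J=t_J=m_J/2$. So the $j$th summand in~\eqref{eq:matching} is at most $8\pi/m_j$. Since $\sum_j8\pi/m_j<1/20$, we have a matching family.

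\begin{theorem}\label{thm:nil A}
For every choice of the $k_j$, the set $\A$ in~\eqref{eq:def A} has properties {\rm(a)} and {\rm(b)} of Theorem~\ref{thm:recurrence}.
\end{theorem}

Property (c) and the failure of recurrence in (d) come from Theorem~\ref{thm:matching}(i). Since $|D_J|\ge(2m_{J-1}-1)|D_{J-1}|$, the set $D_J$ makes up a proportion $1-o(1)$ of the initial segment $D_1\cup\cdots\cup D_J$ of $\A$. Theorem~\ref{thm:matching}(ii) with $\e=(0,1,0,1,\ldots)$ therefore gives the failure of convergence. Together with the count in Lemma~\ref{lem:density}, this proves Theorem~\ref{thm:recurrence}.

For Theorem~\ref{thm:convergence} we use a $3$-query code, namely quadratic polynomials read along a line. Put $R_l=2^{l+3}$, choose integers $K_1<K_2<\cdots$ with $K_l\ge4^l$, and let $M_l=R_lK_l$, $P_1=1$ and $P_{l+1}=M_lP_l$. Define
\begin{equation}\label{eq:def B}
B_J\eqdef\Big\{\sum_{l=1}^Ju_lP_l:\ u_l\in\Z,\ |u_l|\le K_l\Big\},\qquad \B\eqdef\N\cap\bigcup_{J=1}^\infty B_J.
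\end{equation}
We have $B_J\subseteq[-P_{J+1}/8,P_{J+1}/8]$. Hence the digits $u_l$ are unique, and $\B\cap[1,P_{J+1}/2]=B_J\cap\N$.

\begin{proposition}\label{prop:quadratic}
For every real sequence $(c_l)$ there are a transformation $T$ and $f_0,f_1,f_2\in L_\infty(\mu)$ such that every $d=\sum_lu_lP_l\in\B$ satisfies
\begin{equation}\label{eq:quadratic}
\int f_0\cdot T^df_1\cdot T^{2d}f_2\,d\mu=\exp\Big(i\sum_lc_lu_l^2\Big).
\end{equation}
\end{proposition}

\begin{theorem}\label{thm:nil B}
For every choice of the $K_l$, every nilsequence has a mean along the increasing enumeration of the set $\B$ in~\eqref{eq:def B}.
\end{theorem}

Choose $c_l=1/(lK_l^2)$. The average $\omega_l=\E_{|u|\le K_l}\exp(ic_lu^2)$ has positive real part, and $\omega_l=1+i/(3l)+O(l^{-2})$. Thus $\prod_{l\le J}\omega_l=(\omega+o(1))J^{i/3}$ for some $\omega\neq0$, and this product has no limit. The right side of~\eqref{eq:quadratic} is even in the digit sequence, so its average over $B_J\cap\N$ is $\prod_{l\le J}\omega_l+o(1)$. Theorem~\ref{thm:convergence} therefore follows from Proposition~\ref{prop:quadratic}, Theorem~\ref{thm:nil B} and Lemma~\ref{lem:density}.

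\section{Preliminaries}\label{sec:prem}

We collect here the known results that the proofs rely on.

Furstenberg's correspondence principle~\cite{Fur81} will be used in the following form. Let $I_N\subseteq\Z^k$ be cubes whose side lengths tend to infinity, and let $h_N$ be maps from $\Z^k$ to a fixed compact metric space $\mathcal K$. Then there are a measure preserving action $(T^v)_{v\in\Z^k}$, a $\mathcal K$-valued measurable function $f$, and a subsequence of $N$ along which the law of $(h_N(x+v))_{v\in\Z^k}$, for $x$ uniform in $I_N$, converges weakly to the law of $(f\circ T^v)_{v\in\Z^k}$. Indeed, any weak limit of these laws is shift invariant.

The next facts can be found in~\cite{HK18,Lei05}. In a nilsystem, the orbit closure $Y$ of any point is a nilmanifold, and there is $r\in\N$ such that $g^r$ preserves each connected component of $Y$ and acts on it as a totally ergodic nilsystem. If $g$ is an irrational nilrotation of $X$, then $Y=X$ and one can take $r=1$. An $s$-step nilsystem carries a continuous, measure preserving action of a compact abelian group, the {\em vertical group}, which commutes with the translation and whose quotient is an $(s-1)$-step nilsystem. For any continuous action of a compact abelian group on $X$, the functions that transform by a character span a dense subspace of $C(X)$. Every nilsequence can be written as $F(g^n\Gamma)$ with $G$ connected and simply connected.

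Suppose that $G$ is connected and simply connected, with Lie algebra $\g$; we refer to~\cite{CG90} for what follows. The group $G$ can be realized as a closed group of unipotent matrices. The $\Z$-span $\Lambda$ of $\log\Gamma$ is a lattice in $\g$ with rational structure constants, and $\log\Gamma$ contains an integer multiple of $\Lambda$. A subspace of $\g$ is {\em rational} if it is spanned by elements of $\Lambda$, and a {\em rational subgroup} is a connected subgroup with rational Lie algebra. The center is rational, and $\Gamma$ induces a lattice in every rational subgroup and in every quotient by a rational normal subgroup. For every $q_0\in\N$ there is $r\in\N$ such that
\begin{equation}\label{eq:period}
\forall\,x\in q_0^{-1}\Lambda,\ \forall\,z\in\Lambda,\qquad \exp(x+rz)\Gamma=\exp(x)\Gamma.
\end{equation}
This holds because every term of the Baker--Campbell--Hausdorff expansion of $\log(\exp(-x)\exp(x+rz))$ contains $rz$.

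We shall need Weyl's inequality in several variables, which is the case $G=\R$ of~\cite[Theorem~8.6]{GT12}, as corrected in the erratum. For $k\in\N$ and $\eta>0$ there is $C\in\N$ with the following property. Let $p$ be a real polynomial of degree at most $k$ in $k$ variables, and let $I_1,\ldots,I_k\subseteq\Z$ be intervals with at least $C$ elements. If $|\E_{n\in I_1\times\cdots\times I_k}e(p(n))|\ge\eta$, then there is $r\in\{1,\ldots,C\}$ such that the coefficient $\alpha$ of each monomial $n_{i_1}\cdots n_{i_k}$ of degree $k$ satisfies
\begin{equation}\label{eq:weyl}
\|r\alpha\|_\T\le\frac{C}{|I_{i_1}|\cdots|I_{i_k}|}.
\end{equation}
We also use the elementary estimate, valid for intervals with $|I|\ge2$,
\begin{equation}\label{eq:dirichlet}
1-\left|\E_{n\in I}e(n\theta)\right|\gtrsim\min\left\{1,|I|\cdot\|\theta\|_\T\right\}^2.
\end{equation}

Finally, let $W$ be a countable abelian group, and let $\varphi:W\to\R/\Z$ be a polynomial map, meaning that all of its iterated differences of some fixed order vanish. Then for every F\o lner sequence $(\Phi_J)$ in $W$,
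\begin{equation}\label{eq:ZK}
\lim_{J\to\infty}\E_{w\in\Phi_J}e(\varphi(w))\quad\text{exists}.
\end{equation}
This is Zorin-Kranich's convergence theorem~\cite[Theorem~1.1]{ZK16}, applied to rotations of the circle.

\section{Relating locally decodable codes to multiple correlations}\label{sec:codes}

The coloring in the next proof is a two-variable version of the one of Alweiss~\cite{Alw25}, who colors $n\in\Z$ according to the value of $\sum_j(e(\alpha_jn)-1)$.

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Encode $\e\in\{0,1\}^\N$ by the absolutely convergent series
$$
C_\e(x,y)\eqdef\sum_{j=1}^\infty\e_j\big(e(\alpha_jx+\beta_jy)-1\big),\qquad (x,y)\in\Z^2.
$$
In direction $d$ the decoder outputs
\begin{align*}
\Box_dC_\e(x,y)&\eqdef C_\e(x,y)-C_\e(x+d,y)-C_\e(x,y+d)+C_\e(x+d,y+d)\\
&=\sum_{j=1}^\infty\e_j\,e(\alpha_jx+\beta_jy)\big(e(\alpha_jd)-1\big)\big(e(\beta_jd)-1\big).
\end{align*}
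By~\eqref{eq:matching}, for all $d\in D_J$ and $(x,y)\in\Z^2$,
\begin{equation}\label{eq:decode}
\left|\Box_dC_\e(x,y)-4\e_J\,e(\alpha_Jx+\beta_Jy)\right|\le\frac1{20}.
\end{equation}

For (i), let $\e_j=1$ for all $j$, and color $(x,y)$ by the residues modulo $7$ of $\lfloor\Re C_\e(x,y)\rfloor$ and $\lfloor\Im C_\e(x,y)\rfloor$. Suppose that a square with corner $(x,y)$ and side $d\in D$ is monochromatic, and put $\xi=\Box_dC_\e(x,y)$. Then $\Re\xi$ and $\Im\xi$ are both within $2$ of $7\Z$. By~\eqref{eq:decode} we have $3<|\xi|<5$. The upper bound forces $|\Re\xi|,|\Im\xi|\le2$, which contradicts the lower bound. The second assertion of (i) follows by applying the correspondence principle to the indicator of a color class, along squares in which that class has density at least $1/49$.

For (ii), apply the correspondence principle to $h=e(\Re C_\e/16)$. The integral in the statement is then a limit of averages of $e(\Re\Box_dC_\e/16)$ over large squares. Write $c(x,y)=\cos(2\pi(\alpha_Jx+\beta_Jy))$. By~\eqref{eq:decode},
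$$
\left|e\left(\Re\Box_dC_\e/16\right)-e\left(\e_Jc/4\right)\right|\le\frac{2\pi}{320}<0.02.
$$
This settles the case $\e_J=0$. If $\e_J=1$, use $\cos(\pi c/2)\le1-c^2$ and the fact that $c^2$ has mean $1/2$, since $2\alpha_J\notin\Z$.
\end{proof}

The next proof combines Behrend's sum of squares of digits~\cite{Beh46} with the carry-free embedding into $\Z$ from~\cite{BG22}. Sums of infinitely many squares are also the theme of~\cite{Alw25}.

\begin{proof}[Proof of Proposition~\ref{prop:quadratic}]
Write each integer $x\ge0$ as $\sum_lx_lP_l$ with $0\le x_l<M_l$, and let $C(x)=\frac1{4\pi}\sum_lc_lx_l^2$. Put $C(x)=0$ for $x<0$. Let $\Omega_J$ consist of those $x\in[0,P_{J+1})$ with $2K_l\le x_l<M_l-2K_l$ for all $l\le J$. Its density in $[0,P_{J+1})$ tends to $\kappa=\prod_l(1-4/R_l)>0$.

If $x\in\Omega_J$ and $d=\sum_lu_lP_l\in B_J$, then $x+d$ and $x+2d$ have digits $x_l+u_l$ and $x_l+2u_l$. Therefore
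$$
C(x)-2C(x+d)+C(x+2d)=\frac1{2\pi}\sum_lc_lu_l^2.
$$
Now apply the correspondence principle, on the intervals $[0,P_{J+1})$, to the maps $h_J=\left(\kappa^{-1}\mathbf 1_{\Omega_J}e(C),\,e(-2C),\,e(C)\right)$.
\end{proof}

\begin{lemma}\label{lem:density}
If $\delta(N)\to0$, and $(k_j)$ and $(K_l)$ grow sufficiently fast, then $\A$ and $\B$ each have at least $\delta(N)N$ elements in $[1,N]$ for all large $N$.
\end{lemma}

\begin{proof}
Let $J\ge2$ and $Q_J\le N<Q_{J+1}$. We have $|\Sigma_{J-1}|\ge Q_J/(m_1\cdots m_{J-1})$. The set $\A\cap[1,N]$ contains $D_{J-1}$, which has at least $|\Sigma_{J-1}|/(2m_J)$ elements. It also contains at least $\lfloor N/(m_J^2Q_J)\rfloor\cdot|\Sigma_{J-1}|$ elements of $D_J$. Hence
$$
|\A\cap[1,N]|\ge\frac{N}{2m_1\cdots m_{J-1}m_J^3}.
$$
Similarly, let $P_J/2\le N<P_{J+1}/2$. Then $\B\cap[1,N]$ contains $B_{J-1}\cap\N$, as well as $yP_J+B_{J-1}$ for every integer $1\le y\le\min\{K_J,N/P_J-1/8\}$. So, with an absolute implied constant,
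$$
|\B\cap[1,N]|\gtrsim|B_{J-1}|\min\left\{K_J,\frac N{P_J}\right\}\ge\frac{N}{R_1\cdots R_J}.
$$
In both bounds the coefficient of $N$ depends only on $J$. Choose $k_{J-1}$ and $K_{J-1}$ so large that $\delta(N)$ is below this coefficient for all $N\ge Q_J$ and all $N\ge P_J/2$, respectively.
\end{proof}

\section{Relating the decoding directions to nilsystems}\label{sec:nil}

\subsection{The four-query directions}
The following lemma adapts to convolution products the classical induction along a tower of abelian extensions, which goes back to Furstenberg~\cite{Fur61}.

\begin{lemma}\label{lem:tower}
Let $C_1,C_2,\ldots\subseteq\Z$ be nonempty finite sets such that $\liminf_j|\E_{c\in C_j}e(c\theta)|<1$ for every irrational $\theta$. Let $(X,T)$ be a totally ergodic nilsystem, and put $A_j=\E_{c\in C_j}T^c$. Then for every $F\in C(X)$ the functions $A_1\cdots A_JF$ converge uniformly to $\int F$.
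\end{lemma}

\begin{proof}
We induct on the step, starting from the one-point system. We may assume that $F$ transforms by a character of the vertical group. If this character is trivial, the inductive hypothesis applies to $F$.

Otherwise $\int F=0$, so by total ergodicity the spectral measure $\sigma_F$ gives no mass to the rationals. Writing $F_L=A_1\cdots A_LF$, dominated convergence gives
$$
\|F_L\|_2^2=\int\prod_{j=1}^L\left|\E_{c\in C_j}e(c\theta)\right|^2d\sigma_F(\theta)\xrightarrow[L\to\infty]{}0.
$$
For $J>L$ we have $|F_J|^2\le A_{L+1}\cdots A_J|F_L|^2$ pointwise. The function $|F_L|^2$ is invariant under the vertical group, so the inductive hypothesis applies to it with the sets $(C_j)_{j>L}$. Hence $\limsup_J\|F_J\|_\infty\le\|F_L\|_2$. Now let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nil A}]
Fix an irrational $\theta$, and list the place values $Q_1,m_1Q_1,m_1^2Q_1,Q_2,\ldots$ in increasing order. Infinitely many pairs $p,bp$ of consecutive place values satisfy $\|p\theta\|_\T\ge1/(2b)$. Otherwise we would eventually have $\|bp\theta\|_\T=b\|p\theta\|_\T\ge2\|p\theta\|_\T>0$ at every step, which is impossible. For each such pair,
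$$
\left|\E_{0\le s<b}e(sp\theta)\right|\le\frac1{b\sin(\pi/(2b))}\le\frac1{\sqrt2}.
$$
If $p\in\{Q_j,m_jQ_j,m_j^2Q_j\}$, then at least half of $Q_jS_j$ can be partitioned into progressions of length $b$ and difference $p$. Therefore, for infinitely many $j$,
\begin{equation}\label{eq:gap}
\left|\E_{c\in Q_jS_j}e(c\theta)\right|\le\frac12+\frac1{2\sqrt2}<1.
\end{equation}

Let $\psi(n)=F(g^nx)$ be a nilsequence, and let $Y$ and $r$ be associated with $x$ as in Section~\ref{sec:prem}. Since $r\mid m_r$, there is $L$ with $r\mid Q_{L+1}$. By~\eqref{eq:gap} for $\theta/r$, Lemma~\ref{lem:tower} applies to $g^r$ on each component of $Y$, with the sets $r^{-1}Q_jS_j$ for $j>L$. Let $Y_h$ be the component that contains $g^hx$, with its Haar probability measure. We obtain, uniformly in $y\in r\Z$,
\begin{equation}\label{eq:limit A}
\lim_{J\to\infty}\E_{d\in\Sigma_J}\psi(y+d)=\E_{h\in\Sigma_L}\int_{Y_h}F.
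\end{equation}

For fixed $J\ge L$, every initial segment of $\A$ is, apart from at most $2Q_{J+1}$ elements, a disjoint union of sets $y+\Sigma_J$ with $y\in Q_{J+1}\Z\subseteq r\Z$. Hence the mean of $\psi$ along $\A$ exists and equals the right side of~\eqref{eq:limit A}. For an irrational nilrotation this is $\int_XF$, which proves (a). For $\psi=\mathbf 1_{r\Z}$ it is the proportion of multiples of $r$ in $\Sigma_L$. This is positive because $0\in\Sigma_L$, which proves (b).
\end{proof}

\subsection{The three-query directions}
Orbits along $\B$ need not be equidistributed, and we have to show that they cannot drift as the phase in~\eqref{eq:quadratic} does. We prove that the part of an orbit that does not average out factors into a convergent random product and a periodic term. This factorization is modeled on that of Green and Tao~\cite{GT12}, but it involves infinitely many variables.

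Let $V_L$ be the space of finitely supported real sequences $u=(u_l)_{l\ge1}$ with $u_l=0$ for $l\le L$, and let $\ee_1,\ee_2,\ldots$ be the coordinate vectors. Define
$$
d(u)\eqdef\sum_lu_lP_l,\qquad t_l(u)\eqdef\frac1{P_{l+1}}\sum_{i\le l}u_iP_i,\qquad \rho_l\eqdef M_l\ee_l-\ee_{l+1}.
$$
Then
\begin{equation}\label{eq:carry}
t_l(u)=\frac{u_l+t_{l-1}(u)}{M_l},\qquad d(\rho_l)=0,\qquad t_i(\rho_l)=\mathbf 1_{\{i=l\}}.
\end{equation}
Let $U_1,U_2,\ldots$ be independent, with $U_l$ uniform on $\{-K_l,\ldots,K_l\}$. Fix two arbitrary sequences of integers with $|y_J|\le K_{J+1}$ and $|y_J'|\le K_{J+2}$, and for $J\ge L$ put
$$
U^{L,J}\eqdef\sum_{L<l\le J}U_l\ee_l+y_J\ee_{J+1}+y_J'\ee_{J+2}.
$$

From now on $G$ is connected and simply connected, $X=G/\Gamma$, $g\in G$, and $g^t=\exp(t\log g)$ for $t\in\R$. Quotients of $G$ are equipped with the images of $\Gamma$ and $g$. Fix a norm on $\g$.

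A function on $V_L$ is a {\em polynomial} if its restrictions to the finite dimensional coordinate subspaces are polynomials of uniformly bounded degree. A family of vectors in $\g$ has {\em bounded denominators} if it lies in $q_0^{-1}\Lambda$ for some $q_0\in\N$. A map $\gamma:V_L\to G$ is {\em rational} if $\gamma(0)=1$ and $\log\gamma$ is a polynomial whose coefficients have bounded denominators. In that case, by~\eqref{eq:period}, for integer $u$ the point $\gamma(u)\Gamma$ is determined by the class of $\log\gamma(u)$ in a finite group $q_0^{-1}\Lambda/r\Lambda$. This class depends only on $u$ modulo $q=q_0r$, and we call $q$ a {\em period} of $\gamma$.

A sequence $v=(v_l)_{l>L}$ in $\g$ is {\em admissible} if it has bounded denominators and $\sum_l\|v_l\|^2/R_l^2<\infty$. For $u\in V_L$ we then define
$$
\pi_v(u)\eqdef\lim_{j\to\infty}\exp\big(t_j(u)v_j\big)\cdots\exp\big(t_{L+1}(u)v_{L+1}\big).
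$$
The limit exists because $t_l(u)=d(u)/P_{l+1}$ for large $l$, and $\|v_l\|/P_{l+1}\lesssim1/K_l$. By the Baker--Campbell--Hausdorff formula, $\log\pi_v$ is a polynomial of degree at most the step of $G$, with linear part $\sum_lt_l(u)v_l$. By~\eqref{eq:carry}, for $l>L$,
\begin{equation}\label{eq:shift pi}
\forall\,u\in V_{l-1},\ \forall\,t\in\R,\qquad \pi_v(u+t\rho_l)=\pi_v(u)\exp(tv_l).
\end{equation}

\begin{definition}\label{def:tame}
The group $G$, with the given $\Gamma$ and $g$, is tame if there are $L$, an admissible $v$ and a rational $\gamma$ such that
\begin{equation}\label{eq:tame}
\forall\,u\in V_L,\qquad g^{d(u)}=\pi_v(u)\gamma(u).
\end{equation}
A function $F\in C(X)$ is null if $\lim_{J\to\infty}\E F\big(g^{h+d(U^{L,J})}\Gamma\big)=0$ for all $L\ge0$ and $h\in\Z$.
\end{definition}

The identity~\eqref{eq:tame} persists when $L$ is increased. The null functions form a closed subspace of $C(X)$.

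\begin{lemma}\label{lem:freeze}
Let $v=(v_l)_{l>L}$ be admissible, $F\in C(X)$ and $\eta>0$. For every sufficiently large $L'$ there is a $G$-valued function $\Pi_{L'}$ of $U_{L+1},\ldots,U_{L'}$ such that for all large $J$,
$$
\E\sup_{x\in X}\left|F\big(\pi_v(U^{L,J})x\big)-F(\Pi_{L'}x)\right|\le\eta.
$$
\end{lemma}

\begin{proof}
Realize $G$ as a closed group of matrices, and use the Hilbert--Schmidt norm. Put $\tau_L=0$ and $\tau_l=(U_l+\tau_{l-1})/M_l$, so that $|\tau_l|\le2/R_l$. Let $Y_l=\exp(\tau_lv_l)-I$, $\Pi_L=I$ and $\Pi_l=(I+Y_l)\Pi_{l-1}$. Write $\overline Y_l$ for the conditional expectation of $Y_l$ given $U_1,\ldots,U_{l-1}$. Since $\E U_l=0$ and $\|v_l\|\lesssim R_l$,
$$
\|Y_l\|^2+\|\overline Y_l\|\lesssim\sigma_l\eqdef\frac{\|v_l\|^2}{R_l^2}+\frac1{K_l},\qquad\text{and}\qquad\sum_l\sigma_l<\infty.
$$
It follows that $\E\|\Pi_l\|^2\le(1+O(\sigma_l))\E\|\Pi_{l-1}\|^2$, so $(\Pi_l)$ is bounded in $L_2$. In the decomposition
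$$
\Pi_l-\Pi_{l-1}=(Y_l-\overline Y_l)\Pi_{l-1}+\overline Y_l\Pi_{l-1},
$$
the first terms are martingale differences with second moments $O(\sigma_l)$, and the second terms have $L_2$ norms $O(\sigma_l)$. Hence $\Pi_l$ converges in $L_2$ to a random element $\Pi_\infty$ of $G$.

We have $|t_l(U^{L,J})|\le2/R_l$ for $l\in\{J+1,J+2\}$, and $|t_l(U^{L,J})|\le1/M_l$ for $l>J+2$. Thus $\pi_v(U^{L,J})\Pi_J^{-1}\to I$ uniformly, and $\pi_v(U^{L,J})\to\Pi_\infty$ in probability. The lemma follows, because the map that sends $a\in G$ to $F(a\,\cdot)\in C(X)$ is bounded and continuous.
\end{proof}

\begin{lemma}\label{lem:tame converges}
If $G$ is tame, then $\E F\big(g^{d(U^{0,J})}\Gamma\big)$ converges as $J\to\infty$ for every $F\in C(X)$.
\end{lemma}

\begin{proof}
Take $L,v,\gamma$ as in~\eqref{eq:tame}, and a period $q$ of $\gamma$. After conditioning on $U_1,\ldots,U_L$ and translating $F$, it suffices to treat $\E F(\pi_v(U^{L,J})\gamma(U^{L,J})\Gamma)$. Fix $\eta>0$, and take $L'$ as in Lemma~\ref{lem:freeze} with $\sum_{l>L'}q/K_l\le\eta$. Replacing $\pi_v(U^{L,J})$ by $\Pi_{L'}$ changes the expectation by at most $\eta$ for large $J$.

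Now condition on $U_{L+1},\ldots,U_{L'}$, which take finitely many values. Let $w\in W=\bigoplus_{l>L'}\Z/q\Z$ be the reduction of the remaining coordinates of $U^{L,J}$. By Fourier expansion on $q_0^{-1}\Lambda/r\Lambda$, the quantity $F(\Pi_{L'}\gamma(U^{L,J})\Gamma)$ is a finite linear combination, not depending on $J$, of terms $e(\varphi(w))$ with $\varphi:W\to\R/\Z$ polynomial. The law of $w$ is within total variation distance $\eta$ of the uniform measure on a coset of $\bigoplus_{L'<l\le J}\Z/q\Z$. These cosets form a F\o lner sequence in $W$. So by~\eqref{eq:ZK}, our sequence is eventually within $O(\eta)$ of a convergent sequence. Since $\eta$ is arbitrary, it converges.
\end{proof}

\begin{lemma}\label{lem:intersection}
Let $N_1,\ldots,N_k$ be rational normal subgroups of $G$, with intersection $N$. If every $G/N_i$ is tame, then so is $G/N$.
\end{lemma}

\begin{proof}
The product $\prod_iG/N_i$ is tame; let $v,\gamma$ satisfy~\eqref{eq:tame} there. The Lie algebra of $G/N$ embeds in that of the product, by a rational linear map, as a rational subalgebra $\g'$ containing $\log g$. Let $n_l$ be the coefficient of $u_l$ in $\log\gamma$. Comparing linear terms in~\eqref{eq:tame} gives
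$$
n_l=P_l\log g-\sum_{i\ge l}\frac{P_l}{P_{i+1}}v_i,\qquad\text{and hence}\qquad v_l=n_{l+1}-M_ln_l.
$$
The sum has norm $O(\sum_{i\ge l}1/K_i)$, so the distance from $n_l$ to $\g'$ tends to $0$. The $n_l$ have bounded denominators and $\g'$ is rational, so $n_l\in\g'$ for large $l$. Thus $v_l\in\g'$ for large $l$. After increasing $L$, both $\pi_v$ and $\gamma$ take values in $G/N$, and~\eqref{eq:tame} holds there.
\end{proof}

In the next two lemmas we assume that the center of $G$ is $Z=\exp(\R\zeta)$, where $\zeta\neq0$ is a rational multiple of an element of $\Lambda$, and that $F\in C(X)$ satisfies
\begin{equation}\label{eq:central}
\forall\,t\in\R,\ \forall\,x\in X,\qquad F(\exp(t\zeta)x)=e(t)F(x).
\end{equation}
The first of these lemmas is where the condition $R_l/K_l\to0$ rules out drift.

\begin{lemma}\label{lem:extension}
If $G/Z$ is tame and $F$ is not null, then $G$ is tame.
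\end{lemma}

\begin{proof}
Lift the data in~\eqref{eq:tame} from $G/Z$ to $G$ by a rational linear section $\g/\R\zeta\to\g$. This gives an admissible $v$, a rational $\gamma$ and a real polynomial $p$ with $p(0)=0$ such that
\begin{equation}\label{eq:lift}
\forall\,u\in V_L,\qquad g^{d(u)}=\exp(p(u)\zeta)\,\pi_v(u)\gamma(u).
\end{equation}
Among all such representations, with $L$ allowed to vary, choose one in which the degree $k$ of $p$ is smallest. We record two facts about $p$.

First, substitute $u+t\rho_l$ for $u\in V_{l-1}$ in~\eqref{eq:lift}, where $l>L$. By~\eqref{eq:carry} and~\eqref{eq:shift pi},
$$
\exp\big((p(u)-p(u+t\rho_l))\zeta\big)=\exp(tv_l)\,\gamma(u+t\rho_l)\,\gamma(u)^{-1}.
$$
Since $\rho_l$ is an integer vector, the logarithm of the right side is a polynomial in $(t,u)$ whose coefficients have a common denominator independent of $l$. Taking the coefficient of $t$, we find $q_1\in\N$ such that for every $l>L$,
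\begin{equation}\label{eq:rational derivative}
(M_l\partial_l-\partial_{l+1})p\ \text{ has coefficients in $q_1^{-1}\Z$ on $V_{l-1}$},
\end{equation}
where $\partial_l=\partial/\partial u_l$.

Second, since $F$ is not null, after increasing $L$ and conditioning on finitely many digits we find $h\in\Z$ with
$$
\limsup_{J\to\infty}\left|\E\, e\big(p(U^{L,J})\big)F\big(g^h\pi_v(U^{L,J})\gamma(U^{L,J})\Gamma\big)\right|>0.
$$
By Lemma~\ref{lem:freeze} this remains true with $\Pi_{L'}$ in place of $\pi_v(U^{L,J})$, for some $L'$. We may assume that $K_{L'}\ge2q$, where $q$ is a period of $\gamma$. Given a finite set $S$ of indices larger than $L'$, choose $J\ge\max S$ for which the modulus of the expectation exceeds half of its upper limit. Condition on the $U_l$ with $l\notin S$, and on the residues modulo $q$ of the $U_l$ with $l\in S$. The factor involving $F$ is then constant. Hence there is $\eta>0$, independent of $S$, such that
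\begin{equation}\label{eq:bias}
\Big|\E_{u\in\prod_{l\in S}I_l}\,e(p_S(u))\Big|\ge\eta.
\end{equation}
Here $p_S$ is obtained from $p$ by fixing the variables outside $S$, and each $I_l$ is a progression with difference $q$ and at least $K_l/q$ terms.

Suppose that $k\ge2$, and let $p^{(k)}$ be the homogeneous part of $p$ of degree $k$. A monomial of degree $k$ in the variables from $S$ has the same coefficient in $p_S$ as in $p$. Apply Weyl's inequality~\eqref{eq:weyl} to~\eqref{eq:bias} for all $k$-element sets $S$ of large indices. On $V_{L''}$, for some $L''$, we obtain a decomposition $p^{(k)}=p'+p''$ into homogeneous polynomials of degree $k$. The coefficients of $p'$ lie in $(C!\,q^k)^{-1}\Z$, and the coefficient of $u_{l_1}\cdots u_{l_k}$ in $p''$ is $O(1/(K_{l_1}\cdots K_{l_k}))$.

By~\eqref{eq:rational derivative}, the coefficients of $(M_l\partial_l-\partial_{l+1})p''$ on $V_{l-1}$ are rational, with a common denominator independent of $l$. Since $k\ge2$, they are also $O(M_l/K_l^2)=O(R_l/K_l)$, which tends to $0$. After increasing $L''$, they therefore vanish for all $l>L''$. That is,
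$$
\forall\,l>L'',\ \forall\,u\in V_{l-1},\ \forall\,t\in\R,\qquad p''(u+t\rho_l)=p''(u).
$$
Starting from any $u\in V_{L''}$, use this identity to remove the lowest nonzero coordinate repeatedly. This preserves $d(u)$, so for all large $j$,
$$
|p''(u)|=\left|p''\big(d(u)P_j^{-1}\ee_j\big)\right|\lesssim\left|d(u)/P_j\right|^k.
$$
Letting $j\to\infty$ gives $p''=0$. We can therefore absorb $\exp(p^{(k)}(u)\zeta)$ into $\gamma$ on $V_{L''}$, which contradicts the minimality of $k$.

Thus $p(u)=\sum_l\lambda_lu_l$ is linear. The left side of~\eqref{eq:bias} is now a product over $l\in S$, and~\eqref{eq:dirichlet} yields $\sum_lK_l^2\|q\lambda_l\|_\T^2<\infty$. After absorbing into $\gamma$ a linear form with coefficients in $q^{-1}\Z$, we may assume that $\sum_lK_l^2\lambda_l^2<\infty$. Put $z_l=M_l\lambda_l-\lambda_{l+1}$. By~\eqref{eq:rational derivative} these numbers lie in $(qq_1)^{-1}\Z$, and $\sum_lz_l^2/R_l^2<\infty$. So $\tilde v_l=v_l+z_l\zeta$ is an admissible sequence. Summation by parts, using~\eqref{eq:carry}, gives
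$$
\sum_{L<l\le j}t_l(u)z_l=\sum_{L<l\le j}\lambda_lu_l-\lambda_{j+1}t_j(u)\xrightarrow[j\to\infty]{}p(u).
$$
Hence~\eqref{eq:lift} reads $g^{d(u)}=\pi_{\tilde v}(u)\gamma(u)$, and $G$ is tame.
\end{proof}

Say that $g$ is {\em generic} if it lies in no proper rational subgroup of $G$. This property passes to quotients by rational normal subgroups. Suppose that $w\in\log\Gamma$ satisfies
\begin{equation}\label{eq:w}
w\notin\R\zeta\qquad\text{and}\qquad[w,\g]\subseteq\R\zeta.
\end{equation}
For a $Z$-invariant $H\in C(X)$ the function $t\mapsto H(\exp(tw)x)$ has period $1$, and we denote its mean by $H^w(x)$. The next proof uses the commutator argument of Parry~\cite{Par70}.

\begin{lemma}\label{lem:parry}
Let $g$ be generic, and let $w\in\log\Gamma$ satisfy~\eqref{eq:w}. If $H-H^w$ is null for every $Z$-invariant $H\in C(X)$, then $F$ is null.
\end{lemma}

\begin{proof}
The centralizer of $w$ is a proper rational subalgebra, so $[w,\log g]=\beta\zeta$ with $\beta\ne0$. Thus $g^a\exp(\tau w)=\exp(-a\tau\beta\zeta)\exp(\tau w)g^a$. For $a,a'\in\Z$ the function $H_{a,a'}(x)=F(g^ax)\overline{F(g^{a'}x)}$ is $Z$-invariant. If $a\ne a'$ and $\tau=1/(2\beta(a-a'))$, then by~\eqref{eq:central},
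$$
H_{a,a'}(\exp(\tau w)x)=-F(\exp(\tau w)g^ax)\,\overline{F(\exp(\tau w)g^{a'}x)}.
$$
As $|a-a'|\to\infty$ we have $\tau\to0$, so the right side is $-H_{a,a'}(x)+o(1)$ uniformly in $x$. Averaging along $\exp(\R w)$ gives $\|H_{a,a'}^w\|_\infty\to0$.

Fix $L$ and $h$. For $L'>L$, let $a,a'$ be independent copies of $\sum_{L<l\le L'}U_lP_l$, and put $H(x)=|\E F(g^ax)|^2=\E H_{a,a'}(x)$. By Cauchy--Schwarz and the hypothesis,
$$
\limsup_{J\to\infty}\left|\E F\big(g^{h+d(U^{L,J})}\Gamma\big)\right|^2\le\limsup_{J\to\infty}\E H\big(g^{h+d(U^{L',J})}\Gamma\big)\le\|H^w\|_\infty.
$$
As $L'\to\infty$ we have $|a-a'|\to\infty$ in probability, so $\|H^w\|_\infty\to0$.
\end{proof}

Call a function in $C(X)$ {\em elementary} if it transforms by a character of the center of $G$, and in addition it is either null or invariant under a rational normal subgroup $N$ for which $G/N$ is tame.

\begin{proposition}\label{prop:span}
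If $g$ is generic, then the elementary functions span a dense subspace of $C(X)$.
\end{proposition}

\begin{proof}
We induct on $\dim G$; the trivial group is tame. It suffices to approximate a function $F$ that transforms by a character $\chi$ of the torus $Z/(Z\cap\Gamma)$, where $Z$ is the center. Suppose that $\chi$ is trivial on a nontrivial rational subgroup $Z_0\subseteq Z$. Then the inductive hypothesis for $G/Z_0$ applies to $F$, and elementary functions for $G/Z_0$ lift to elementary functions for $G$. Otherwise $\dim Z=1$ and $\chi$ is nontrivial, so~\eqref{eq:central} holds for a suitable $\zeta$. We may assume that $F$ is not null.

Consider all rational normal subgroups that contain $Z$ and have a tame quotient, and let $N$ be their intersection. By dimension, $N$ is the intersection of finitely many of them. So $G/N$ is tame by Lemma~\ref{lem:intersection}.

Suppose that $N\ne Z$. The Lie algebra of $N/Z$ is a nonzero rational ideal, so it meets the center of $\g/\R\zeta$ in a nonzero rational subspace. Hence the Lie algebra of $N$ contains some $w\in\log\Gamma$ satisfying~\eqref{eq:w}. Let $H$ be elementary for $G/Z$. Since $w$ is central modulo $\R\zeta$, either $H^w=H$ or $H^w=0$. So $H-H^w$ is null if $H$ is null. If $H$ is not null, then it is $N$-invariant, and $H-H^w=0$. By the inductive hypothesis for $G/Z$, it follows that $H-H^w$ is null for every $Z$-invariant $H\in C(X)$. Lemma~\ref{lem:parry} now shows that $F$ is null, a contradiction.

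Thus $G/Z$ is tame. By Lemma~\ref{lem:extension} so is $G$, and $F$ is elementary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nil B}]
Write the nilsequence as $\psi(n)=F(g^n\Gamma)$ with $G$ connected and simply connected. After replacing $G$ by the smallest rational subgroup containing $g$, we may assume that $g$ is generic. By Proposition~\ref{prop:span} and Lemma~\ref{lem:tame converges}, the sequence
$$
\E\,\psi\big(d(U^{0,J})\big)=\E_{d\in B_J}\psi\big(d+y_JP_{J+1}+y_J'P_{J+2}\big)
$$
converges for every choice of $(y_J)$ and $(y_J')$. Alternating between two choices shows that the limit $\lambda$ does not depend on the choice. Taking the worst choice for each $J$, we conclude that the average of $\psi$ over $B_J+yP_{J+1}+y'P_{J+2}$ tends to $\lambda$ uniformly in $|y|\le K_{J+1}$ and $|y'|\le K_{J+2}$.

Let $P_{J+2}/2\le N<P_{J+3}/2$. Then $\B\cap[1,N]=B_{J+2}\cap[1,N]$. The above translates of $B_J$ partition $B_{J+2}$ and lie in disjoint intervals. At least $K_{J+1}$ of them are contained in $[1,N]$, and at most two others meet $[1,N]$. Hence the average of $\psi$ over $\B\cap[1,N]$ tends to $\lambda$ as $N\to\infty$.
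\end{proof}

\end{document}
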